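\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\newcommand{\FF}{\mathcal F}
\newcommand{\JJ}{\mathcal J}
\newcommand{\VV}{\mathcal V}
\newcommand{\Di}{D_{\rm i}}
\newcommand{\De}{D_{\rm e}}

\title{Szeg\H{o} orthogonal polynomials with respect to a continuous weight:
canonical representation and the exact range of strong asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mart\'{\i}nez-Finkelshtein, McLaughlin and Saff expanded the polynomials orthogonal on the unit circle with respect to a positive analytic weight in a series of iterated Cauchy transforms. We determine how much regularity this expansion needs. For a positive weight with modulus of continuity $\omega$, it is a complete asymptotic expansion, uniform along almost every ray, as soon as $\omega(t)=o(|\log t|^{-1/2})$. For every modulus of continuity that violates this condition, even the leading term fails almost everywhere for some weight. For general measures we prove that Szeg\H{o}'s asymptotics holds almost everywhere if the Verblunsky coefficients satisfy $\sum|\alpha_n|^2\log n<\infty$, and that the logarithm is optimal. The main tools are the conformal invariance of a Riemann--Hilbert problem and the variation norm Carleson theorem.
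\end{abstract}

\section{Introduction and background}

Let $\D$ be the open unit disc, $\T$ its boundary, and $m$ the normalized arc length on $\T$. The norms $\|\cdot\|_p$ and the words ``almost everywhere'' refer to $m$. A finite positive measure $d\mu=w\,dm+d\mu_s$ on $\T$ with infinite support has monic orthogonal polynomials $\Phi_n$ and orthonormal polynomials $\varphi_n=\Phi_n/\|\Phi_n\|_{L^2(\mu)}$. When the singular part $\mu_s$ vanishes we speak of the \emph{weight} $w$. With $\Phi_n^*(z)=z^n\overline{\Phi_n(1/\bar z)}$, the \emph{Verblunsky coefficients} $\alpha_n\in\D$ satisfy
\begin{equation}\label{rec}
\Phi_{n+1}^*=\Phi_n^*-\alpha_nz\Phi_n,\qquad
\|\Phi_{n+1}\|^2_{L^2(\mu)}=(1-|\alpha_n|^2)\|\Phi_n\|^2_{L^2(\mu)}.
\end{equation}

One has $\sum|\alpha_n|^2<\infty$ exactly when $\log w\in L^1$. In that case let $\Di$ and $\De$ be the restrictions to $|z|<1$ and $|z|>1$ of the Szeg\H{o} function
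\[
D(z)=\exp\Big(\frac12\int_\T\frac{t+z}{t-z}\,\log w(t)\,dm(t)\Big).
\]
Then $\De(z)=1/\overline{\Di(1/\bar z)}$. On $\T$ we have $w=\Di/\De=|\Di|^2$, and the \emph{scattering function} $\FF=\Di\De$ is unimodular. By Szeg\H{o}'s theorem, $\|\Phi_n\|_{L^2(\mu)}$ decreases to $\Di(0)$, and
\begin{equation}\label{szego}
\lim_{n\to\infty}\varphi_n^*(z)\Di(z)=1
\end{equation}
locally uniformly in $\D$. These facts can be found in \cite[Ch.~1, 2]{Simon}.

For a positive \emph{analytic} weight, Mart\'{\i}nez-Finkelshtein, McLaughlin and Saff \cite[Theorem 1]{MMS} represented $\Phi_n$, for large $n$, by series of iterated Cauchy transforms of $z^n\FF$. These series refine \eqref{szego} to all orders, on $\T$ as well as off it. Mi\~na-D\'{\i}az \cite{MD} carried the expansion over to analytic curves. Riemann--Hilbert methods have also been applied to weights of finite smoothness \cite{MM} and to weights in Beurling algebras \cite{DO}. In prediction theory, Inoue, Kasahara and Bingham \cite{IK,BIK,KB} obtained the corresponding series for the coefficients of $\Phi_n$ for much wider classes of weights. Their results concern coefficients and mean convergence, and do not control the size of the terms at points of $\T$.

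On $\T$, even the range of validity of the leading term \eqref{szego} has been unknown; see the account in \cite[\S1]{BN}. Let $\omega$ be the modulus of continuity of a positive weight $w$, viewed as a function of the angle. The classical Dini condition $\int_0^1\omega(t)\,dt/t<\infty$ gives \eqref{szego} uniformly on $\T$. For convergence almost everywhere, the criteria recorded in \cite{BN,Den2} are local versions of this condition and general theorems on orthogonal series. Chief among the latter is the Menshov--Rademacher condition
\begin{equation}\label{MR}
\sum_{n\ge1}|\alpha_n|^2\log^2n<\infty .
\end{equation}
For $\omega(t)=|\log t|^{-\beta}$, both the Dini condition and \eqref{MR} cover $\beta>1$. Bessonov and Nicolau \cite[\S2]{BN} proved that \eqref{szego} holds almost everywhere in the strong Ces\`aro sense if
\begin{equation}\label{BNcond}
\log w\in L^\infty,\qquad \sum_{k\ge1}|\widehat{\log w}(k)|^2\log k<\infty .
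\end{equation}
In the opposite direction, Denisov \cite{Den1,Den2} disproved the strong form of the nonlinear Carleson conjecture, and found a positive continuous weight for which $\varphi_n^*$ diverges at every point of $\T$.

Our aim is to close this gap, for the whole expansion of \cite{MMS}. We prove that the expansion is asymptotic to all orders, uniformly along almost every ray from the origin, if
\begin{equation}\label{hyp}
\lim_{t\to0}\omega(t)\sqrt{\log(1/t)}=0 .
\end{equation}
No weaker condition on $\omega$ yields even \eqref{szego} almost everywhere. We also replace $\log^2n$ in \eqref{MR} by $\log n$, and show that nothing smaller will do. In particular, \eqref{BNcond} implies ordinary convergence. Our examples concern the limit \eqref{szego} itself. Whether $|\varphi_n^*|$ converges almost everywhere whenever $\log w\in L^1$ is a different question, which we do not settle; see \cite{Pol} for Dirac systems and \cite[\S1.5]{BN} for its status.

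Section~\ref{sec:rep} introduces the canonical series and gives the representation for every degree. The asymptotic results, including the main one (Theorem~\ref{thm:main}), are stated in Section~\ref{sec:asy}. The positive statements are proved in Section~\ref{sec:RH}, and the examples showing optimality are built in Section~\ref{sec:ex}.

\section{Canonical representation for bounded weights}\label{sec:rep}

Let $P_+$ be the projection of $L^2$ onto the Hardy space $H^2$, let $P_-=I-P_+$, and let $H^2_-=P_-L^2$. The Cauchy transform
\[
\CC g(z)=\frac1{2\pi i}\oint_\T\frac{g(t)}{t-z}\,dt
\]
equals $P_+g$ inside $\T$ and $-P_-g$ outside. Inner and outer boundary values carry the subscripts $+$ and $-$. For $s\in L^\infty$ define functions holomorphic off $\T$ by
\begin{equation}\label{deff}
f^{(0)}[s]=1,\quad
f^{(2k+1)}[s]=-\CC\big(s\,f^{(2k)}_+[s]\big),\quad
f^{(2k+2)}[s]=\CC\big(\bar s\,f^{(2k+1)}_-[s]\big).
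\end{equation}
\emph{On $\T$ we give the even terms their inner boundary values and the odd terms their outer ones.} If $H_s:H^2\to H^2_-$ is the Hankel operator $H_sf=P_-(sf)$, then on $\T$
\begin{equation}\label{hankel}
f^{(2k)}[s]=(H_s^*H_s)^k1,\qquad f^{(2k+1)}[s]=H_s(H_s^*H_s)^k1 .
\end{equation}

Multiplying $w$ by a constant changes neither $\Phi_n$ nor $\FF$. So, whenever we use the canonical series, we assume $\int\log w\,dm=0$, that is, $\Di(0)=\De(\infty)=1$. The canonical functions and series are
\[
f_n^{(k)}=f^{(k)}[z^n\FF],\qquad
\EE_n=\sum_{k\ge0}f_n^{(2k)},\qquad \II_n=\sum_{k\ge0}f_n^{(2k+1)} .
\]

\begin{theorem}\label{thm:rep}
Let $w$ be a weight with $0<w_0\le w\le w_1<\infty$, and put $q=(w_1-w_0)/(w_1+w_0)$. For every $n\ge0$ and $k\geq 1$ we have $\|f_n^{(k)}\|_2\le q^{k-1}\|f_n^{(1)}\|_2$. The series $\EE_n$ and $\II_n$ converge absolutely almost everywhere on $\T$ and locally uniformly off $\T$, and
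\begin{equation}\label{rep}
\Phi_n=\begin{cases}
z^n\De\,\EE_n,&|z|>1,\\
z^n\De\,\EE_n-\II_n/\Di,&\text{a.e.\ on }\T,\\
-\II_n/\Di,&|z|<1 .
\end{cases}
\end{equation}
Moreover,
\begin{equation}\label{tail}
\sum_{k\ge n}|\alpha_k|^2\le\frac{\|f_n^{(1)}\|_2^2}{1-q^2}
=\frac1{1-q^2}\sum_{k>n}|\widehat\FF(-k)|^2 .
\end{equation}
\end{theorem}

In substance this representation is known from \cite{IK,BIK,KB}. We include a short proof because we need this particular form.

\begin{remark}
Let $\FF^{\pm1}$ be analytic in the relevant halves $\rho<|z|<1$ and $1<|z|<1/\rho$ of an annulus, as in \cite{MMS}, and let $\rho<r<1$. Moving the contours in \eqref{deff} to $|t|=r$ for odd terms and to $|t|=1/r$ for even terms gives the functions used in \cite{MMS}. Away from its contour, the $k$-th function is then bounded by a constant independent of $k$ times $\|f_n^{(k-1)}\|_2$. By analytic continuation, \eqref{rep} becomes \cite[Theorem 1]{MMS}, without its restriction on $n$.
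\end{remark}

\section{Asymptotic behavior}\label{sec:asy}

Theorem~\ref{thm:rep} does not say that the successive terms are small at a given point of $\T$ when $n\to\infty$. Our main result supplies this information.

\begin{theorem}\label{thm:main}
Let $w$ be a positive continuous weight and
\[
\delta_n=\omega(1/n)\sqrt{\log n}.
\]
There is a constant $C$, depending only on $\max w/\min w$, with the following property. For almost every $\zeta\in\T$ there is $n_0(\zeta)$ such that, for all $n\ge n_0(\zeta)$, $k\ge1$ and $r\ge0$,
\begin{equation}\label{terms}
|f_n^{(k)}(r\zeta)|\le
\begin{cases}
(C\delta_n)^k,&\text{if }(-1)^k(1-r)\ge0,\\
(C\delta_n)^k+2(C\delta_n)^{k-1},&\text{otherwise.}
\end{cases}
\end{equation}
Consequently, if \eqref{hyp} holds, then \eqref{rep} is a complete asymptotic expansion, uniformly on almost every ray. In particular, with a larger constant $C'$, for almost every $\zeta$, all large $n$ and all $K\ge0$,
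\begin{equation}\label{trunc}
\Big|\Phi_n(\zeta)-\zeta^n\De(\zeta)\sum_{2k\le K}f_n^{(2k)}(\zeta)
+\frac1{\Di(\zeta)}\sum_{2k+1\le K}f_n^{(2k+1)}(\zeta)\Big|\le(C'\delta_n)^{K+1},
\end{equation}
and
\begin{equation}\label{lead}
\sup_{0\le r\le1}|\Phi_n^*(r\zeta)\Di(r\zeta)-1|\le C'\delta_n .
\end{equation}
\end{theorem}

\begin{remark}
For comparison, a routine argument gives uniformity in the whole plane under the Dini condition. Namely, \eqref{terms} holds for all $n\ge2$, everywhere off $\T$ and a.e.\ on $\T$, with $\delta_n$ replaced by
\[
\Delta_n=\omega(1/n)\log n+\int_0^{1/n}\omega(t)\,dt/t .
\]
Indeed, let $p_l$ be a trigonometric polynomial of degree at most $n_l=n^{2^l}$ with $\|1/w-p_l\|_\infty\le C\omega(1/n_l)$. Since $\FF=\Di^2/w$, for $f\in H^\infty$ we have
\[
P_-(z^n\FF f)=\sum_{l\ge0}P_-\big(z^n\Di^2(p_{l+1}-p_l)f\big).
\]
The $l$-th function has no frequencies below $-n_{l+1}$, so $P_-$ acts on it through a kernel of $L^1$ norm $O(\log n_{l+1})$. The sum is therefore $O(\Delta_n)\|f\|_\infty$. The adjoint is treated in the same way, and \eqref{hankel}, \eqref{deff} and the maximum principle finish the argument. The point of Theorem~\ref{thm:main} is that, almost everywhere, each iteration costs only $\sqrt{\log n}$, and no integrability of $\omega(t)/t$ is needed.
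\end{remark}

For the leading term we can treat arbitrary measures. Fix $A>1$ and let $\Gamma(\zeta)=\{z\in\overline\D:|z-\zeta|\le A(1-|z|)\}$ be the Stolz angle at $\zeta$, vertex included.

\begin{theorem}\label{thm:weyl}
If the Verblunsky coefficients of $\mu$ satisfy $\sum_{n\ge1}|\alpha_n|^2\log n<\infty$, then for almost every $\zeta\in\T$
\begin{equation}\label{stolz}
\lim_{n\to\infty}\ \sup_{z\in\Gamma(\zeta)}|\varphi_n^*(z)\Di(z)-1|=0 .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:BN}
If a weight satisfies \eqref{BNcond}, then \eqref{stolz} holds for almost every $\zeta\in\T$.
\end{corollary}

Both theorems are best possible. By a \emph{modulus of continuity} we mean a continuous, nondecreasing, subadditive function $\Omega$ with $\Omega(0)=0$.

\begin{theorem}\label{thm:sharp}
Let $\Omega$ be a modulus of continuity, and $\{\lambda_n\}$ a positive nondecreasing sequence.
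\begin{enumerate}
\item[(i)] If $\limsup_{t\to0}\Omega(t)\sqrt{\log(1/t)}>0$, there is a positive weight with $\omega\le\Omega$ for which $\{\varphi_n^*\}$ diverges almost everywhere on $\T$.
\item[(ii)] If $\Omega(t)/t\to\infty$ as $t\to0$, there is a positive weight with $\omega\le\Omega$ such that
\[
\limsup_{n\to\infty}\frac{|f_n^{(2)}(\zeta)|}{\Omega(1/n)^2\log n}>0\qquad\text{for almost every }\zeta\in\T .
\]
\item[(iii)] If $\liminf\lambda_n/\log n=0$, there is a positive continuous weight with $\sum\lambda_n|\alpha_n|^2<\infty$ for which $\{\varphi_n^*\}$ diverges almost everywhere on $\T$.
\end{enumerate}
\end{theorem}

Part (ii) shows that the factor $\sqrt{\log n}$ in \eqref{terms} cannot be lowered even in the H\"older classes of order less than one. The other two parts, with Theorems~\ref{thm:main} and~\ref{thm:weyl}, give the exact ranges.

\begin{corollary}
Formula \eqref{szego} holds almost everywhere on $\T$
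\begin{enumerate}
\item[(a)] for all positive weights with $\omega\le\Omega$ if and only if $\Omega(t)=o(|\log t|^{-1/2})$;
\item[(b)] for all measures with $\sum\lambda_n|\alpha_n|^2<\infty$ if and only if $\liminf\lambda_n/\log n>0$.
\end{enumerate}
\end{corollary}

\section{Riemann--Hilbert analysis along a ray}\label{sec:RH}

We shall use the following observation repeatedly. If $s=\sigma+h$ with $h\in H^\infty$, then $H_s=H_\sigma$. So $f^{(k)}[s]=f^{(k)}[\sigma]$ where $(-1)^k(1-|z|)\ge0$. On the other side of $\T$, \eqref{deff} gives
\begin{equation}\label{other}
\begin{aligned}
f^{(2k+1)}[s]&=f^{(2k+1)}[\sigma]-h\,f^{(2k)}[\sigma],&&|z|<1,\\
f^{(2k+2)}[s]&=f^{(2k+2)}[\sigma]-\overline{h(1/\bar z)}\,f^{(2k+1)}[\sigma],&&|z|>1 .
\end{aligned}
\end{equation}
If $\log w$ is bounded and $p$ is a trigonometric polynomial of degree at most $N$, such a decomposition is
\begin{equation}\label{split}
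z^N\FF=z^N\FF\,(1-wp)+h,\qquad h=z^N\Di^2p\in H^\infty .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
Let $s=z^n\FF$. Taking $p=2/(w_0+w_1)$ in \eqref{split} gives $\|H_s\|\le q<1$. With \eqref{hankel} and \eqref{deff}, this proves the norm bound and all the convergence statements.

Put $U=\EE_{n,+}\in H^2$ and $V=\II_{n,-}\in H^2_-$. By \eqref{deff}, $\II_{n,+}=V-sU$ and $\EE_{n,-}=U-\bar sV$. Hence on $\T$
\[
-\II_{n,+}/\Di=z^n\De U-V/\Di=z^n\De\,\EE_{n,-}.
\]
The left side lies in $H^2$. The right side has no frequencies above $n$, and its $n$-th coefficient is $1$. So their common value is a monic polynomial $Q$ of degree $n$. Now
\[
Qw=z^n\Di U-V/\De\in z^nH^2+H^2_- .
\]
The Fourier coefficients of $Qw$ of orders $0,\dots,n-1$ thus vanish, and $Q=\Phi_n$. The coefficient of order $n$ gives
\[
\|\Phi_n\|^2_{L^2(\mu)}=U(0)=\sum_{k\ge0}\langle(H_s^*H_s)^k1,1\rangle=1+\sum_{k\ge1}\|f_n^{(k)}\|_2^2 .
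\]
By \eqref{rec} and Szeg\H{o}'s theorem, the left side equals $\prod_{k\ge n}(1-|\alpha_k|^2)^{-1}$, which is at least $1+\sum_{k\ge n}|\alpha_k|^2$. This proves \eqref{tail}.
\end{proof}

Theorem~\ref{thm:main} rests on the following estimate, in which the symbol is merely bounded and the exceptional set does not depend on $n$ or $k$.

\begin{proposition}\label{prop:key}
There is an absolute constant $C$ with the following property. Let $j\ge1$ be an integer and $\|\sigma\|_\infty\le\varepsilon$. Then there is a set $E\subset\T$ with $m(E)\le Cj^{-2}$ such that
\[
\big|f^{(k)}[z^n\sigma](r\zeta)\big|\le(C\varepsilon\sqrt j)^k
\qquad(\zeta\in\T\setminus E,\ \ 0\le n\le2^j,\ \ k\ge1,\ \ r\ge0).
\]
\end{proposition}

We shall realize these functions as Taylor coefficients, in a complex parameter, of the solution of a Riemann--Hilbert problem, and bound that solution one hyperbolic step at a time. A scale-by-scale analysis of a different kind underlies the entropy method of \cite{BD,BN}. Two lemmas are needed. Until the end of the proof of the proposition, all constants are absolute, and $\|\cdot\|$ is the operator norm of a $2\times2$ matrix.

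Let $J$ be a measurable matrix function on $\T$ with $\det J=1$ and $\|J-I\|\le\eta\le1/2$. Consider matrix functions $M$ of Hardy class $H^2$ in $\D$ and in $\{1<|z|\le\infty\}$ that satisfy
\begin{equation}\label{RH}
M_+=M_-J\quad\text{a.e.\ on }\T .
\end{equation}
This is equivalent to $M=M(\infty)+\CC(M_-(J-I))$. The map $X\mapsto P_-(X(J-I))$ has norm at most $\eta$ on row vectors in $L^2$. Hence every row of $M$ is uniquely determined by its value at $\infty$, which can be prescribed. We call the solution with $M(\infty)=I$ \emph{normalized}; any other solution is a constant left multiple of it. The normalized solution satisfies $\|M_\pm-I\|_2\le C\eta$. Also $\det M\equiv1$, because $\det M_+=\det M_-$ belongs to $H^1\cap\overline{H^1}$.

\begin{lemma}\label{lem:mob}
Let $a\in\D$, $a^*=1/\bar a$ and $\phi(u)=(u+a)/(1+\bar au)$. If $z=\phi(u)$ with $|u|\le1/2$ or $2\le|u|\le\infty$, then
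\begin{equation}\label{incr}
|\CC g(z)-\CC g(a^*)|\le C\|g\|_\infty\qquad(g\in L^\infty),
\end{equation}
and every solution of \eqref{RH} satisfies
\begin{equation}\label{step}
M(z)=M(a^*)\big[I+\CC(J-I)(z)-\CC(J-I)(a^*)+O(\eta^2)\big].
\end{equation}
\end{lemma}

\begin{proof}
Composition with $\phi$ preserves the Hardy classes on both sides of $\T$, and $\phi(\infty)=a^*$. Therefore
\[
\CC(g\circ\phi)=(\CC g)\circ\phi-\CC g(a^*),
\]
since both sides have the same jump and vanish at $\infty$. This gives \eqref{incr}. Likewise $M\circ\phi=M(a^*)\widetilde M$, where $\widetilde M$ is the normalized solution for the jump $\widetilde J=J\circ\phi$. In the identity
\[
\widetilde M=I+\CC(\widetilde J-I)+\CC\big((\widetilde M_--I)(\widetilde J-I)\big),
\]
the last density has $L^2$ norm $O(\eta^2)$. Evaluating at $u$ gives \eqref{step}.
\end{proof}

The second lemma uses the variation norm Carleson theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite[Theorem 1.1]{OSTTW}: \emph{if $1<p<\infty$ and $\varrho>\max\{2,p/(p-1)\}$, then the $\varrho$-variation of the sequence of partial Fourier sums of $g$ has $L^p(\T)$ norm at most $C_{p,\varrho}\|g\|_p$.} Put
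\[
\VV g(\zeta)=\sup\Big(\sum_l\Big|\sum_{k_l\le k<k_{l+1}}\widehat g(k)\zeta^k\Big|^3\Big)^{1/3},
\]
the supremum being over finite increasing sequences of integers $k_l$.

\begin{lemma}\label{lem:var}
We have $\|\VV g\|_{12}\le C\|g\|_{12}$ and $\VV(z^ng)=\VV\bar g=\VV g$. Moreover, if $0\le r_0<\dots<r_L<1$, then
\begin{equation}\label{abel}
\Big(\sum_{l<L}|\CC g(\zeta/r_{l+1})-\CC g(\zeta/r_l)|^3\Big)^{1/3}\le\VV g(\zeta).
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows by applying the quoted theorem to $P_+g$ and $P_-g$ and using the M.~Riesz theorem. The two identities are clear. Finally,
\[
\CC g(\zeta/r)=-\sum_{k\ge1}\widehat g(-k)\zeta^{-k}r^k
=-\int_0^1\sum_{k\ge1:\ r^k>x}\widehat g(-k)\zeta^{-k}\,dx .
\]
For fixed $x$ the range of summation is an interval that grows with $r$. So \eqref{abel} follows from Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
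By homogeneity we may take $\varepsilon=1$. Let $N=2^j$ and $T=c/\sqrt j$, where the absolute constant $c\le1/4$ is fixed in Step~1. For complex $\gamma$ with $|\gamma|\le T$, and $0\le n\le N$, let $M_n=M_n(z;\gamma)$ be the normalized solution of \eqref{RH} with
\[
J_n=\begin{pmatrix}1&-\gamma z^n\sigma\\ \gamma z^{-n}\bar\sigma&1-\gamma^2|\sigma|^2\end{pmatrix},
\qquad\eta=2T .
\]
By \eqref{deff}, the row
\[
\Big(\sum_{k\ge0}\gamma^{2k}f^{(2k)}[z^n\sigma],\ \sum_{k\ge0}\gamma^{2k+1}f^{(2k+1)}[z^n\sigma]\Big)
\]
has the jump $J_n$ and equals $(1,0)$ at $\infty$. So it is the first row of $M_n$. It suffices to find $E$ such that
\begin{equation}\label{goal}
\|M_n(r\zeta;\gamma)\|\le C\qquad(\zeta\notin E,\ \ 0\le n\le N,\ \ r\ne1,\ \ |\gamma|\le T).
\end{equation}
Indeed, Cauchy's inequalities in $\gamma$ then bound the $k$-th term by $CT^{-k}$ for $r\ne1$. The case $r=1$ follows by taking radial limits, after adding a null set to $E$.

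\smallskip\noindent\emph{Step 1: the exceptional set.}
Write $J_0=I+\gamma B_1+\gamma^2B_2$. The Taylor coefficients of $M_0$ in $\gamma$ satisfy $M^{(-1)}=0$, $M^{(0)}=I$ and
\[
M^{(k)}=\CC\big(M_-^{(k-1)}B_1+M_-^{(k-2)}B_2\big),\qquad k\ge1 .
\]
Let $G_k(\zeta)=\sup_{r\ne1}\|M^{(k)}(r\zeta)\|$. The M.~Riesz theorem and the radial maximal theorem give $\|G_k\|_4\le C_1^k$. Thus $G=\sum_{k\ge1}(2C_1)^{-k}G_k$ has $\|G\|_4\le1$. Take $c=\min\{1/4,1/(2C_1)\}$ and
\[
E=\{G>j^{1/2}\}\cup\{\VV\sigma>j^{1/6}\}.
\]
By Chebyshev's inequality and Lemma~\ref{lem:var}, $m(E)\le Cj^{-2}$. From now on fix $\zeta\notin E$. Then
\begin{equation}\label{M0}
\|M_0(r\zeta)-I\|\le2C_1T\,G(\zeta)\le1,\qquad r\ne1 .
\end{equation}

\smallskip\noindent\emph{Step 2: down to distance $N^{-2}$ from the circle.}
Let $L=2j$ and $r_l=1-2^{-l}$, $0\le l\le L$. For $r_l\le r\le r_{l+1}$ we have $(r-r_l)/(1-rr_l)\le1/2$. So Lemma~\ref{lem:mob}, with $a=r_l\zeta$, applies to both $z=r\zeta$ and $z=\zeta/r$.

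Let $B$ be the off-diagonal part of $J_n$, and put
\[
X_l=M_n(\zeta/r_l),\qquad A_l=\CC B(\zeta/r_l),\qquad d_l=A_{l+1}-A_l .
\]
Thus $X_0=I$ and $A_0=0$. Since $J_n-I-B=O(T^2)$, formulas \eqref{incr} and \eqref{step} give
\begin{equation}\label{Xrec}
X_{l+1}=X_l\big(I+d_l+O(T^2)\big).
\end{equation}
Let $v=2Tj^{1/6}=2cj^{-1/3}\le1/2$. By Lemma~\ref{lem:var} and H\"older's inequality, for every $n$,
\[
\|A_l\|\le v,\qquad\sum_{l<L}\|d_l\|\le vL^{2/3}.
\]
To remove the linear term from \eqref{Xrec}, set $Y_l=X_l(I+A_l)^{-1}$. Then $Y_0=I$ and
\[
Y_{l+1}=Y_l\Big[I+\big(A_ld_l+O(T^2)\big)(I+A_{l+1})^{-1}\Big].
\]
Therefore
\[
\|Y_l\|\le\exp\big(2v^2L^{2/3}+CLT^2\big)\le C,\qquad l\le L .
\]
So the $X_l$ are bounded. Another use of \eqref{incr} and \eqref{step} proves \eqref{goal} for $r\le r_L$ and for $r\ge1/r_L$.

\smallskip\noindent\emph{Step 3: the remaining segment.}
Let $\Lambda=\operatorname{diag}(1,z^n)$, so that $J_n=\Lambda^{-1}J_0\Lambda$. Then
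\[
R=M_n\Lambda^{-1}M_0^{-1}
\]
has $R_+=R_-$. As $\det M_0=1$, the entries of $M_0^{-1}$ are, up to sign, those of $M_0$. Hence $z^nR_+\in H^1$, $R_-\in\overline{H^1}$ and $\|R_\pm\|_1\le C$. It follows that $R$ is a polynomial in $1/z$ of degree at most $N$ whose coefficients are bounded by $C$.

Since $r_L=1-N^{-2}$, we get $\|R'\|\le CN^2$ on the segment joining $r_L\zeta$ to $\zeta/r_L$. This segment has length $O(N^{-2})$, and $\Lambda^{\pm1}$ are bounded on it. At its end point $r_L\zeta$, the matrix $R$ is bounded by Step~2 and \eqref{M0}. So $R$ is bounded on the whole segment. By \eqref{M0}, so is $M_n=RM_0\Lambda$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N=2^j$. Jackson's theorem, applied to $1/w$, gives a trigonometric polynomial $p$ of degree at most $N$ with $\|1-wp\|_\infty\le C\omega(1/N)$. Put $\sigma=z^N\FF(1-wp)$. By \eqref{split},
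\[
z^n\FF=z^{n-N}\sigma+z^{n-N}h,\qquad N\le n\le2N,
\]
where $h\in H^\infty$, and $\|h\|_\infty=\|wp\|_\infty\le2$ for large $j$. Apply Proposition~\ref{prop:key} to $\sigma$. By the Borel--Cantelli lemma, almost every $\zeta$ lies in only finitely many of the exceptional sets. For $N\le n\le2N$ we have $\omega(1/N)\sqrt j\le3\delta_n$. So the first line of \eqref{terms} follows, and \eqref{other} gives the second.

If $\delta_n\to0$, summing geometric series in \eqref{rep} gives \eqref{trunc}. Finally, $\Phi_n^*(z)\Di(z)=\overline{\EE_n(1/\bar z)}$ in $\D$, so \eqref{terms} yields \eqref{lead}.
\end{proof}

The proof of Theorem~\ref{thm:weyl} follows the classical argument of Kolmogorov, Seliverstov and Plessner \cite[Ch.~XIII, \S1]{Zyg}. Through the Christoffel--Darboux formula, that argument would apply if the polynomials were known to be bounded. We obtain the bound from a stopping time, which is possible because the partial sums under study are the $\Phi_n^*$ themselves.

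\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
We may assume $\mu(\T)=1$. By \eqref{rec},
\[
\Phi_n^*=1-z\sum_{k<n}c_k\varphi_k,\qquad c_k=\alpha_k\|\Phi_k\|_{L^2(\mu)},\quad|c_k|\le|\alpha_k| .
\]
Since $|\Di|^2dm\le d\mu$, the functions $\Di\Phi_n^*$ converge in $H^2$. Their limit is the constant $\Di(0)$ by \eqref{szego}, and
\[
\|\Di\Phi_n^*-\Di(0)\|_2^2\le\sum_{k\ge n}|\alpha_k|^2 .
\]
The right side is summable along $N_j=2^{2^j}$. By the nontangential maximal theorem, \eqref{stolz} therefore holds along $\{N_j\}$ for almost every $\zeta$. Write $\|f\|_\zeta=\sup_{\Gamma(\zeta)}|f|$. For almost every $\zeta$ both $\|\Di\|_\zeta$ and $\|1/\Di\|_\zeta$ are finite, so $\sup_j\|\Phi^*_{N_j}\|_\zeta<\infty$. It remains to show that
\begin{equation}\label{osc}
\max_{N_j<n\le N_{j+1}}\|\Phi_n^*-\Phi_{N_j}^*\|_\zeta\to0\quad\text{a.e.}
\end{equation}

Fix an integer $b\ge1$. Let $E_j$ be the set of $\zeta$ for which $\|\Phi_{N_j}^*\|_\zeta\le b$ and the maximum in \eqref{osc} exceeds $1/b$. For $\zeta\in E_j$, let $n(\zeta)$ be the first $n>N_j$ with $\|\Phi_n^*-\Phi^*_{N_j}\|_\zeta>1/b$. In $\overline\D$ we have $|\Phi_k|\le|\Phi_k^*|$, and so $|\Phi_{k+1}^*|\le2|\Phi_k^*|$. Consequently
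\begin{equation}\label{stop}
\|\varphi_k\|_\zeta\le\|\varphi_k^*\|_\zeta\le b':=2(b+1)/\Di(0),\qquad N_j\le k\le n(\zeta).
\end{equation}

Choose measurable functions $z(\zeta)\in\Gamma(\zeta)$ and $e(\zeta)\in\T$ such that $e(\zeta)\sum_{N_j\le k<n(\zeta)}c_k\varphi_k(z(\zeta))>1/b$. Integrate over $E_j$, apply the Cauchy--Schwarz inequality in $k$, and expand the square. This gives
\begin{equation}\label{TT}
\frac{m(E_j)^2}{b^2}\le\sum_{N_j\le k<N_{j+1}}|c_k|^2\ \iint_{E_j\times E_j}|S(\zeta,\xi)|\,dm(\zeta)\,dm(\xi),
\end{equation}
where
\[
S(\zeta,\xi)=\sum_{N_j\le k<\min\{n(\zeta),n(\xi)\}}\varphi_k(z(\zeta))\,\overline{\varphi_k(z(\xi))}.
\]
The Christoffel--Darboux formula \cite[\S2.2]{Simon} reads
\[
(1-z\bar y)\sum_{k<n}\varphi_k(z)\overline{\varphi_k(y)}
=\varphi_n^*(z)\overline{\varphi_n^*(y)}-\varphi_n(z)\overline{\varphi_n(y)} .
\]
For $z\in\Gamma(\zeta)$ and $y\in\Gamma(\xi)$, each of $1-|z|$, $1-|y|$, $|z-y|$ is at most $|1-z\bar y|$. Hence $|\zeta-\xi|\le(2A+1)|1-z\bar y|$. With \eqref{stop}, this shows that
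\[
|S(\zeta,\xi)|\le b'^2\min\Big\{N_{j+1},\frac{4(2A+1)}{|\zeta-\xi|}\Big\}.
\]
The double integral in \eqref{TT} is thus at most $C\,m(E_j)\log N_{j+1}$, with $C$ independent of $j$. As $\log N_{j+1}=2\log N_j$, we obtain
\[
m(E_j)\le2Cb^2\sum_{N_j\le k<N_{j+1}}|\alpha_k|^2\log k .
\]
So $\sum_jm(E_j)<\infty$ for every $b$, and the Borel--Cantelli lemma proves \eqref{osc}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BN}]
By Parseval's identity, $\sum_k|\widehat g(k)|^2\log(1+|k|)$ is comparable to $\int_0^1\|g(e^{it}\cdot)-g\|_2^2\,dt/t$. By \eqref{BNcond}, these quantities are finite for the conjugate function $\tilde u$ of $u=\log w$. They are then finite for $\FF=e^{i\tilde u}$, a Lipschitz function of $\tilde u$. Multiplying \eqref{tail} by $1/n$ and summing over $n$ gives the hypothesis of Theorem~\ref{thm:weyl}.
\end{proof}

\section{Examples of divergence}\label{sec:ex}

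The mechanism behind our examples is the one used by Denisov \cite{Den1,Den2}. Adjacent bumps are switched on at increasing frequencies, and the Hilbert transform of their squares produces a logarithm. A related effect for a quadratic term appears in \cite{MTT}. To reach the exact thresholds, $K$ bumps must fit into only $O(K^2)$ frequencies, and the higher terms must be controlled. Proposition~\ref{prop:key} provides this control.

Let $j\ge4$, $N=2^j$ and $K=\lfloor\sqrt N/2\rfloor$. Define
\[
F(z)=\frac1K\sum_{k=0}^{K-1}z^k,\qquad
\psi_l(z)=F(ze^{-2\pi il/K})^2,\qquad
g_j=z^{N+1}\sum_{l=0}^{K-1}z^{4Kl}\psi_l .
\]
The discrete Parseval identity gives $\sum_{l<K}|\psi_l|=1$ on $\T$. So $\|g_j\|_\infty\le1$. The frequencies of $g_j$ lie in $(N,2N]$.

\begin{lemma}\label{lem:block}
For each $\zeta\in\T\setminus\{1\}$ and all large $j$ there is an $n$ with $0\le n\le N$ such that $|f^{(2)}[z^{N+n}\bar g_j](\zeta)|\ge j/40$.
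\end{lemma}

\begin{proof}
Let $\zeta=e^{ix}$, $0<x<2\pi$, and $x_l=2\pi l/K-x$. Choose $\nu$ with $2\pi/K\le x_\nu<4\pi/K$; for large $j$ we have $\nu<K$. Take $n=4K\nu\le N$ and $s=z^{N+n}\bar g_j$. Since $\deg\psi_l=2K-2$,
\[
P_-s=z^{n-1}\sum_{\nu\le l<K}z^{-4Kl}\overline{\psi_l}.
\]
The product $\overline{P_+s}\,P_-s$ has only negative frequencies, so on $\T$
\[
f^{(2)}[s]=P_+|P_-s|^2=\sum_{\nu\le l<K}P_+|\psi_l|^2+\sum_{\nu\le l'<l<K}z^{4K(l-l')}\psi_l\overline{\psi_{l'}} .
\]
The last sum has modulus at most $1$. The first sum equals $\sum_{\nu\le l<K}\chi(e^{-ix_l})$ at $\zeta$, where $\chi=P_+|F|^4$.

Write $|F|^4=\sum b_kz^k$. Then $b_k=b_{-k}$, and $b_k=0$ for $|k|>2K-2$. The polynomial $F^2$ has $2K-1$ coefficients, with sum $1$. Hence $1/(2K)\le b_0\le\|F\|_2^2=1/K$. The second differences of $\{b_k\}$ are the Fourier coefficients of $-|1-z|^2|F|^4$. As $|1-z||F|\le2/K$, they are bounded by $4K^{-3}$; so is $b_1-b_0$, which is half of one of them. The identity
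\[
(1-z)^2\chi-(1-z)b_0=(b_1-b_0)z+\sum_{k=1}^{2K-1}(b_{k+1}-2b_k+b_{k-1})z^{k+1}
\]
now gives
\[
\Big|\chi(z)-\frac{b_0}{1-z}\Big|\le\frac8{K^2|1-z|^2},\qquad z\in\T\setminus\{1\}.
\]
The points $x_l$, $\nu\le l<K$, are spaced $2\pi/K$ apart in $[2\pi/K,2\pi-x]$. Therefore, with error terms depending on $x$ only,
\[
-\operatorname{Im}f^{(2)}[s](\zeta)=\frac{b_0}2\sum_{\nu\le l<K}\cot\frac{x_l}2+O(1)
=\frac{b_0K}{2\pi}\log K+O(1)\ge\frac{\log2}{8\pi}\,j-O(1).
\]
Since $\log2/(8\pi)>1/40$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
\emph{The weights.} Let $\theta\le1/2$ be a small absolute constant, fixed below. Let $a_j>0$ satisfy $a_j\to0$ and $2^ja_j\to\infty$. Every infinite set of positive integers contains an infinite subset $\JJ\subset[4,\infty)$ so sparse that, with all indices in $\JJ$,
\begin{equation}\label{sparse}
\sum_ja_j\le\theta,\qquad\sum_{j'>j}a_{j'}\le\theta a_j,\qquad\sum_{j'<j}2^{j'}a_{j'}\le2^ja_j .
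\end{equation}
Put
\[
W=\sum_{j\in\JJ}a_jg_j,\qquad w=|1+W|^{-2}.
\]
This weight is continuous, and $4/9\le w\le4$. Also $\Di=1/(1+W)$, $\Di(0)=1$ and $\FF=(1+\overline W)/(1+W)$.

\smallskip\noindent\emph{The second term is large.} Let $j\in\JJ$ and $N=2^j$. The $g_{j'}$ with $j'<j$ have degree at most $N$. So, modulo $H^\infty$,
\[
z^N\FF\equiv\frac{z^N}{1+W}\sum_{j'\ge j}a_{j'}\bar g_{j'}=a_j(\sigma_1+\theta\sigma_2),
\qquad\sigma_1=z^N\bar g_j,\quad\|\sigma_2\|_\infty\le4 .
\]
For fixed $\zeta$ and $0\le n\le N$, the map $Q(\sigma)=f^{(2)}[z^n\sigma](\zeta)$ is quadratic over the reals. Hence
\[
Q(\sigma_1+\theta\sigma_2)-Q(\sigma_1)=\frac\theta2\big[Q(\sigma_1+\sigma_2)-Q(\sigma_1-\sigma_2)\big]+\theta^2Q(\sigma_2).
\]
Apply Proposition~\ref{prop:key} to $\sigma_1\pm\sigma_2$ and $\sigma_2$. Outside a set of measure $O(j^{-2})$, the right side is at most $C_2\theta j$ in modulus for all $n\le N$, where $C_2$ is absolute. Fix $\theta$ so that $C_2\theta\le1/80$.

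Now apply the proposition to $\sigma_1+\theta\sigma_2$ as well, and use Lemma~\ref{lem:block} and the Borel--Cantelli lemma. For almost every $\zeta$ and all large $j\in\JJ$ we obtain an $n\in[2^j,2^{j+1}]$ such that
\begin{equation}\label{big}
|f_n^{(2)}(\zeta)|\ge\frac{a_j^2\,j}{80},\qquad|f_n^{(k)}(\zeta)|\le(Ca_j\sqrt j)^k\quad(k\ge1),
\end{equation}
with $C$ absolute.

\smallskip\noindent\emph{Divergence.} Suppose that $a_j=\delta/\sqrt j$, with $\delta>0$ sufficiently small. For the $n$ in \eqref{big}, formula \eqref{rep} gives
\[
\overline{\Phi_n^*(\zeta)\Di(\zeta)}-1=f_n^{(2)}(\zeta)-\frac{f_n^{(1)}(\zeta)}{\zeta^n\FF(\zeta)}+O(\delta^3),
\]
with an absolute implied constant. By Carleson's theorem \cite{Car},
\[
f_n^{(1)}(\zeta)=\zeta^n\sum_{k>n}\widehat\FF(-k)\zeta^{-k}\to0\quad\text{a.e.}
\]
Thus $\limsup|\Phi_n^*\Di-1|\ge\delta^2/100$ almost everywhere. On the other hand, $\Phi_n^*\Di\to1$ in $L^2$ by Theorem~\ref{thm:rep}, so a subsequence tends to $1$ almost everywhere. Hence $\{\Phi_n^*\}$ diverges almost everywhere. Since $\|\Phi_n\|_{L^2(\mu)}\to1$, so does $\{\varphi_n^*\}$.

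\smallskip\noindent\emph{The modulus of continuity.} Suppose that $a_j\le c_0\Omega(2^{-j})$ for $j\in\JJ$. Bernstein's inequality gives
\[
\omega(t)\le C\sum_{j\in\JJ}a_j\min\{1,2^jt\}.
\]
By subadditivity, $2^jt\,\Omega(2^{-j})\le2\Omega(t)$ when $2^jt\le1$. By monotonicity, $\Omega(2^{-j})\le\Omega(t)$ when $2^jt>1$. In view of \eqref{sparse}, the terms with $2^jt\le1$ therefore add up to at most $4c_0\Omega(t)$, and the others to at most $2c_0\Omega(t)$. We fix the absolute constant $c_0$ so small that $\omega\le\Omega$.

\smallskip\noindent\emph{Conclusion.} In case (i) we have $\limsup\Omega(2^{-j})\sqrt j>0$. So for small $\delta$ the inequality $a_j=\delta/\sqrt j\le c_0\Omega(2^{-j})$ holds for infinitely many $j$, and we choose $\JJ$ among them.

In case (ii) take $a_j=c_0\Omega(2^{-j})$ and use \eqref{big}.

In case (iii), monotonicity gives $\liminf\lambda_{2^{j+1}}/j=0$. Take $a_j=\delta/\sqrt j$, and choose $\JJ$ so that also $\sum_{j\in\JJ}\lambda_{2^{j+1}}/j<\infty$. Let $j'<j$ be consecutive elements of $\JJ$ and $n=2^{j'+1}$. Modulo $H^\infty$, the function $z^n\FF$ is bounded by $3a_j$, so $\|f_n^{(1)}\|_2\le3a_j$. Then \eqref{tail} yields
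\[
\sum_{2^{j'+1}\le k<2^{j+1}}\lambda_k|\alpha_k|^2\le C\lambda_{2^{j+1}}a_j^2=\frac{C\delta^2\lambda_{2^{j+1}}}{j}.
\]
Summing over $j\in\JJ$ shows that $\sum\lambda_k|\alpha_k|^2<\infty$.
\end{proof}

\end{document}
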